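# The second Lyapunov exponent of a family of K3 surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Filip proved that the top Lyapunov exponent $\lambda_1$ of a variation of Hodge structure of K3 type over a curve is a ratio of degrees. We determine exactly which full spectra $(\lambda_1,\lambda_2)$ occur over any given curve. For Lefschetz pencils of quartic surfaces, which all have the same monodromy and $\lambda_1=1/106$, we show that $\lambda_2$ is a real-analytic function of the pencil with range exactly $(0,1/106)$. In particular $\lambda_2$ is transcendental for almost every pencil, and it is not Galois invariant.

## 1. Introduction

Let $X=\Gamma\backslash\mathbb H$ be a hyperbolic Riemann surface of finite type, with its metric of curvature $-1$. Write $\chi>0$ for the absolute value of its Euler characteristic. A *variation of K3 type* is a polarized real variation of Hodge structure $H$ over $X$ with Hodge numbers $(1,n,1)$. After adding a trivial summand we may assume $n\ge3$. Its Lyapunov exponents for the unit speed geodesic flow are
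$$\lambda_1\ge\lambda_2\ge0=\dots=0\ge-\lambda_2\ge-\lambda_1 .$$

### Previous results

Filip [Fi] proved the following analogue of the Kontsevich–Forni formula [Ko, Fo]:
$$\lambda_1=\frac{\deg H}{\chi},\tag{1}$$
where $\deg H$ is the parabolic degree of $H^{2,0}$. (In [Fi] the formula is displayed with a factor $\frac12$. We check the constant for our normalization in §3.) So for a family of K3 surfaces, $\lambda_1$ is rational and topological. Daniel and Deroin [DD] extended this to compact Kähler bases.

For $\lambda_2$, apart from small monodromy groups such as $SO(2,2)$, the known results are inequalities.

- If the monodromy is Zariski dense, then $0<\lambda_2<\lambda_1$ [EM, Fi].
- Eskin, Kontsevich, Möller and Zorich [EKMZ] bound $\lambda_1+\lambda_2$ from below by degrees of rank two subbundles. The defect in this bound is studied in [DD, Cos, YZ].
- Yu and Zhang [YZ] give an upper bound in terms of the Higgs field.

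To my knowledge, it was not known which pairs $(\lambda_1,\lambda_2)$ occur, nor whether $\lambda_2$ is always rational, or topological, for families of K3 surfaces.

### New results

The first theorem completes (1) to a description of all possible spectra.

**Theorem 1.** *Fix $X$ and $n\ge3$, and let $\mathcal T=\{(x,y):0\le y\le x,\ x+y\le1\}$. The set of pairs $(\lambda_1,\lambda_2)$ of variations of K3 type over $X$ is exactly*

- *$\{(x,y)\in\mathcal T:\chi x\in\mathbb Z\}$ if $X$ is compact;*
- *$\mathcal T$ if $X$ is not compact.*

Theorem 1 allows the real monodromy representation to vary. The next theorem concerns algebraic families with fixed integral monodromy.

Let $B$ be a compact Riemann surface of genus $g$, and let $A$ be a base-point-free line bundle of degree $k\ge1$ on $B$. An element $F\in H^0(B,A)\otimes\mathbb C[x_0,\dots,x_3]_4$ defines a family of quartic surfaces over $B$. Let $\mathcal P$ be the Zariski open set of *Lefschetz families*: those whose discriminant, a section of $A^{108}$, has $108k$ simple zeros. Each gives a variation $H_F$ with $n=19$ over the complement $X_F$ of these zeros. Lefschetz pencils are the case $g=0$, $k=1$.

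**Theorem 2.** *On $\mathcal P$ the top exponent is the constant $\lambda_1=k/(2g-2+108k)$. The second exponent is a real-analytic function on $\mathcal P$, and its image is exactly the open interval $(0,\lambda_1)$.*

**Corollary 3.**

1. *Outside a meagre subset of $\mathcal P$ of measure zero, $\lambda_2$ is transcendental. So are the exponents $(\lambda_1\pm\lambda_2)/2$ of the associated Kuga–Satake family of abelian varieties.*
2. *Let $I,I'\subset(0,1/106)$ be nonempty open intervals. There is a Lefschetz pencil over $\mathbb Q(e^{\pi i/4})$ with $\lambda_2\in I$ that has a Galois conjugate with $\lambda_2\in I'$.*
3. *For every $d\ge1$ and $r\in(0,1)$ there is a smooth family of polarized K3 surfaces of degree $2d$ over a curve with $\lambda_2=r\lambda_1>0$.*

The method does not give an explicit family over $\overline{\mathbb Q}$ with irrational $\lambda_2$.

Theorem 2 rests on three general results: a conformally invariant formula for $\lambda_2$ (Theorem 9), continuity of $\chi\lambda_2$ under degeneration of the base (Theorem 10), and real-analytic dependence on the base (Theorem 11).

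## 2. The Hodge norm

We normalize $dd^cu=(u_{xx}+u_{yy})\,dx\wedge dy=(\Delta u)\,dA$.

Let $V$ be a real quadratic space of signature $(2,n)$, and let
$$D=\{[\omega]\in\mathbb P(V_{\mathbb C}):(\omega,\omega)=0,\ (\omega,\bar\omega)>0\}.$$
A variation of K3 type is a representation $\rho:\Gamma\to O(V)$ together with an equivariant holomorphic map $f=[\omega]:\mathbb H\to D$. The form $\Theta=-dd^c\log(\omega,\bar\omega)$ is the pullback of an invariant Kähler form on $D$, and by Chern–Weil theory
$$\deg H=\frac1{4\pi}\int_X\Theta .$$

Let $P_z$ be the positive plane spanned by $\operatorname{Re}\omega(z)$ and $\operatorname{Im}\omega(z)$. The Hodge norm $\|\cdot\|_z$ is obtained by changing the sign of the form on $P_z^\perp$. For an isotropic vector $v\neq0$ in $V$,
$$\|v\|^2=\frac{4|(v,\omega)|^2}{(\omega,\bar\omega)},\qquad\text{hence}\qquad dd^c\log\|v\|=\tfrac12\Theta.\tag{2}$$

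Let $Z\subset\mathbb P(\Lambda^2V)$ be the compact space of totally isotropic planes, and let $\Pi=\langle v,w\rangle\in Z$. By (2), pairing with $\omega(z)$ is a similarity from $(\Pi,\|\cdot\|_z)$ onto $\mathbb C$. So
$$\tau=(v,\omega)/(w,\omega)$$
is a holomorphic map from $\mathbb H$ to the upper or lower half-plane, with $|\tau|=\|v\|/\|w\|$ and $\|v\wedge w\|=\|w\|^2|\operatorname{Im}\tau|$.

Let $a_\Pi$ be the pullback by $\tau$ of the hyperbolic area form. It depends only on $\Pi$, and
$$dd^c\log\|v\wedge w\|=\Theta-a_\Pi,\qquad 0\le a_\Pi\le C_n\Theta.\tag{3}$$
The upper bound holds because the $a_\Pi$ are pulled back from a compact equivariant family of $(1,1)$-forms on the homogeneous space $D$.

**Lemma 4.** *Let $s_1\ge s_2\ge0$ be the logarithms of the two largest singular values of the identity map $(V,\|\cdot\|_z)\to(V,\|\cdot\|_{z'})$. Then $s_1+s_2\le\operatorname{dist}(z,z')$. In particular $\lambda_1+\lambda_2\le1$.*

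*Proof.* By the Cartan decomposition there are orthogonal isotropic vectors $v,w$, spanning a plane, whose norms are multiplied by $e^{s_1}$ and $e^{-s_2}$. For this plane, $\log|\tau|$ changes by $s_1+s_2$ between $z$ and $z'$. The function $\log|\cdot|$ is $1$-Lipschitz on the hyperbolic half-plane, so the Schwarz–Pick lemma gives the claim. ∎

After moving $f(z)$ to a base point of $D$, Lemma 4 confines $f(B(z,3))$ to a fixed compact set. Cauchy's estimates then give:

**(B)** In a basis orthonormal at $z$, the Gram matrix of the Hodge norm and its inverse are bounded in every $C^k(B(z,2))$, uniformly in $z$.

This property passes to exterior powers and to subrepresentations.

## 3. Harmonic families

In this section $E$ is any real representation of $\Gamma$ with a smooth equivariant family of Euclidean norms $\|\cdot\|_z$. We assume that the gradient and Laplacian of $\log\|\xi\|_z$ are bounded, uniformly in $\xi\ne0$. The Lyapunov exponents $\mu_1\ge\mu_2\ge\cdots$ are then defined. By recurrence they do not depend on the choice of such norms.

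Let $Y\subset\mathbb P(E)$ be closed, invariant and nonempty. A *harmonic family* on $Y$ is a family $(\nu_z)_{z\in\mathbb H}$ of probability measures on $Y$ such that $\nu_{\gamma z}=\gamma_*\nu_z$, and $z\mapsto\int\varphi\,d\nu_z$ is harmonic for every $\varphi\in C(Y)$. These are Garnett's harmonic measures [Ga]. They exist: apply the Markov–Kakutani theorem to the heat semigroup, acting on the weak-$*$ compact convex set of measurable equivariant families. Put
$$d\hat\nu=\frac{d\nu_z\,dA(z)}{2\pi\chi},$$
a probability measure on $\Gamma\backslash(\mathbb H\times Y)$.

Let $M_r$ denote averaging over hyperbolic circles of radius $r$ in the variable $z$. Green's formula reads
$$M_Ru-u=\int_0^R\frac1{\sinh r}\int_0^r\sinh s\;M_s\Delta u\;ds\,dr.\tag{4}$$
The total weight on the right is $2\log\cosh(R/2)=R+O(1)$. Define the uniformly bounded invariant functions
$$G_r(z,\xi)=\frac1r\big(M_r\log\|\xi\|-\log\|\xi\|\big)(z).$$

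**Lemma 5.** *Let $\nu$ be a harmonic family.*

(a) *If $u$ is invariant and $C^2$ in $z$, and $u,\Delta u\in L^1(\hat\nu)$, then $\int\Delta u\,d\hat\nu=0$.*

(b) $\int\Delta\log\|\xi\|\,d\hat\nu=\lim_{r\to\infty}\int G_r\,d\hat\nu$.

*Proof.* The natural measure on pairs of points at distance $r$, taken modulo $\Gamma$, is symmetric. Also $\nu_z$ has the mean value property. Hence $\int M_r\varphi\,d\hat\nu=\int\varphi\,d\hat\nu$ for every invariant integrable $\varphi$. Now integrate (4). ∎

The next lemma is a form of Furstenberg's classical theorem on the growth of vectors.

**Lemma 6.** *If $E$ is irreducible, then $G_r(z,\xi)\to\mu_1$ for all $z$ and all $\xi\ne0$. If moreover $\mu_1>\mu_2$, the convergence is uniform in $\xi$ and locally uniform in $z$.*

*Proof.* For almost every $b\in\partial\mathbb H$, Oseledets' theorem gives a proper subspace $E^<(b)$, depending equivariantly on $b$. Along rays towards $b$, vectors outside $E^<(b)$ grow at rate $\mu_1$ and vectors inside it grow more slowly. For a subspace $L$, put $A_L=\{b:L\subset E^<(b)\}$. We claim that $A_L$ is null whenever $L\ne0$.

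Otherwise, consider the subspaces $L$ of maximal dimension for which $A_L$ has positive measure. They are nonzero and proper. Since $A_L\cap A_{L'}=A_{L+L'}$, the corresponding sets are essentially disjoint. Let $h_L(z)$ be the visual measure of $A_L$ from $z$. Then $\sum h_L^2$ is a bounded subharmonic function on $X$, hence constant. So each $h_L$ is constant, which means that each $A_L$ has full measure. Thus there is only one such $L$, and it is invariant. This contradicts irreducibility.

The first assertion now follows by bounded convergence.

For the second, let $z_j\to z$, $\xi_j\to\xi\ne0$ and $r_j\to\infty$. For almost every $b$, the space $E^<(b)$ is a hyperplane not containing $\xi$. So $\xi_j=c_j\xi+\eta_j$, with $c_j\to1$ and $\eta_j\to0$ in $E^<(b)$. The rays from $z_j$ and from $z$ towards $b$ stay a bounded distance apart. Hence $r_j^{-1}\log\|\xi_j\|$, evaluated at time $r_j$ on the ray from $z_j$, tends to $\mu_1$. The visual measures from the $z_j$ have uniformly bounded densities, so $G_{r_j}(z_j,\xi_j)\to\mu_1$. ∎

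**The constant in (1).** We recall Filip's argument. By (2) and (4), $G_r(z,v)$ is the same for all isotropic $v$. By Fubini, almost every isotropic $v$ lies outside $V^<(b)$ for almost every $b$, so this common value tends to $\lambda_1$. Lemma 5(b), applied on the space of isotropic lines, gives
$$\lambda_1=\frac1{4\pi\chi}\int_X\Theta=\frac{\deg H}{\chi}.$$
In particular, $\lambda_1>0$ when $f$ is not constant.

## 4. A formula for the second exponent

Suppose $f$ is not constant. Let $V_0\subset V$ be the smallest monodromy-invariant subspace containing $P_z$. We will see that it does not depend on $z$. Let $\mathfrak g$ be the Lie algebra of the Zariski closure of $\rho(\Gamma)$. Identify $\mathfrak{so}(V)$ with $\Lambda^2V$ by $(a\wedge b)v=(b,v)a-(a,v)b$.

We use two known facts.

**(H)** The algebra $\mathfrak g$ is reductive, and it is a Hodge substructure of $\mathfrak{so}(V)$ at every point. Indeed, the monodromy is semisimple and its invariant tensors form Hodge substructures ([Sc, 7.22], [De, 1.11–1.13]), and a reductive group is determined by its invariant tensors.

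**(S)** If the monodromy of a variation over $X$ is Zariski dense in a semisimple group, then its Lyapunov vector lies in the open Weyl chamber. This is the theorem of Guivarc'h–Raugi and Goldsheid–Margulis [BQ, Ch. 10], transferred to the geodesic flow in [EM].

The following is a real version of Zarhin's classification [Za].

**Proposition 7.** *Let $\mathfrak h$ be the sum of the noncompact simple ideals of $\mathfrak g$. Then $V_0=\mathfrak hV$. If $\dim V_0\neq4$, exactly one of the following holds.*

(i) *$\dim V_0=3$, $\mathfrak h=\mathfrak{so}(V_0)$ and $\lambda_2=0$.*

(ii) *$V_0=\mathbb C^{1,m}$ with $m\ge2$, $\mathfrak h=\mathfrak{su}(1,m)$ and $\lambda_2=\lambda_1$.*

(iii) *$\dim V_0\ge5$, $\mathfrak h=\mathfrak{so}(V_0)$ and $0<\lambda_2<\lambda_1$.*

*Proof.* Fix $z$ and normalize $(\omega,\bar\omega)=1$. By (H), $\mathfrak g=\mathfrak k\oplus\mathfrak p$, where $\mathfrak k$ preserves $P_z$ and
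$$\mathfrak p_{\mathbb C}=(\bar\omega\wedge T)\oplus(\omega\wedge\bar T)$$
for a subspace $T\subset H^{1,1}_z$. We have $m=\dim T>0$, since otherwise the monodromy would be bounded and $\lambda_1=0$. For $s,t,u\in T$,
$$\big[[\bar\omega\wedge s,\omega\wedge\bar t\,],\bar\omega\wedge u\big]=\bar\omega\wedge\big((s,u)\bar t-(s,\bar t)u-(u,\bar t)s\big).$$
Hence $(s,u)\bar t\in T$. So either $T=\bar T$, or $T$ is totally isotropic.

Let $V'$ be the real form of $\mathbb C\omega\oplus(T+\bar T)\oplus\mathbb C\bar\omega$. If $T=\bar T$, the ideal $\mathfrak p+[\mathfrak p,\mathfrak p]$ is $\mathfrak{so}(V')$. If $T$ is isotropic, then $V'$ has an orthogonal complex structure $I$ with eigenspace $\mathbb C\omega\oplus T$, and this ideal is $\mathfrak{su}(1,m)$. In both cases the complementary ideal lies in $\mathfrak k$, so $\mathfrak h=\mathfrak p+[\mathfrak p,\mathfrak p]$.

Therefore $V'=\mathfrak hV$ is invariant and independent of $z$. Any invariant subspace containing $P_z$ is stable under $\mathfrak p$, so it contains $V'$. Thus $V'=V_0$.

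The Hodge norm is flat on $V_0^\perp$, so the exponents there vanish. This gives (i). In case (ii), the commutant of $\mathfrak h$ in $\operatorname{End}V_0$ is $\mathbb R\oplus\mathbb RI$. So $\pm I$ is independent of $z$ and is an isometry for every Hodge norm. All exponents on $V_0$ then have even multiplicity, and $\lambda_2=\lambda_1$. In case (iii), apply (S) on a finite cover. ∎

We call $H$ *large* in case (iii), and *exceptional* if $\dim V_0=4$. Variations with constant period map count as non-exceptional.

**Lemma 8.** *If $H$ is not exceptional, then $G_r(z,v\wedge w)\to\lambda_1+\lambda_2$ for every $z$ and every isotropic plane $\langle v,w\rangle$.*

*Proof.* We may assume $f$ is not constant. The top exponent of $\Lambda^2V$ is $\lambda_1+\lambda_2$, which gives the upper bound.

The algebra $\mathfrak h\subset\Lambda^2V$ is simple, so it is an irreducible representation of $\Gamma$. The orthogonal projection $\Lambda^2V\to\mathfrak h$ does not increase Hodge norms. By Lemma 6 it suffices to show that $\mathfrak h$ has top exponent $\lambda_1+\lambda_2$, and that $v\wedge w$ has nonzero projection to $\mathfrak h$.

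Let $v_0,w_0$ be the projections of $v,w$ to $V_0$. They are independent, because $V_0^\perp$ is definite. If $\mathfrak h=\Lambda^2V_0$, both claims follow.

In case (ii), let $\mathfrak u=\mathfrak h\oplus\mathbb RI$ be the commutant of $I$ in $\mathfrak{so}(V_0)$. If $x\in V_0$ grows at rate $\lambda_1$, then $x\wedge Ix\in\mathfrak u$ has norm $\|x\|^2$ and grows at rate $2\lambda_1=\lambda_1+\lambda_2$. Since $I$ has constant norm, this exponent occurs in $\mathfrak h$.

The projection of $v\wedge w$ to $\mathfrak u$ is $\frac12(v_0\wedge w_0+Iv_0\wedge Iw_0)$. It is nonzero, because $v\wedge w$ pairs nontrivially with $\Lambda^2P_z\subset\mathfrak u$. As an endomorphism it has rank at most $4<\dim V_0$, so it is not a multiple of $I$. Hence its component in $\mathfrak h$ is nonzero. ∎

**Theorem 9.** *If $H$ is not exceptional, then for every harmonic family $\nu$ on $Z$,*
$$\chi\lambda_2=\deg H-\frac1{2\pi}\int_X\int_Za_\Pi\,d\nu_z(\Pi).\tag{5}$$

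*Proof.* Lemma 5(b), Lemma 8 and (3) give
$$2\pi\chi(\lambda_1+\lambda_2)=4\pi\deg H-\int_X\int_Za_\Pi\,d\nu_z .$$
Now use (1). ∎

Formulas of this kind go back to Forni [Fo], and Daniel and Deroin [DD] prove one for strongly irreducible flat bundles. What matters here is that (5) holds for *every* harmonic family, even when $\Lambda^2V$ is reducible. Its right side does not involve the hyperbolic metric, so we can pass to limits.

## 5. Degeneration of the base

Let $H$ be a variation over a finite disjoint union $X=\bigsqcup X^i$ of hyperbolic curves of finite type. Let $H_j$ be variations over curves $X_j$, with the same $n$. We say that $H_j$ *converges* to $H$ if there are orientation-preserving smooth embeddings $\iota_j:X\to X_j$ with the following properties.

- The pulled-back complex structures converge to that of $X$, smoothly on compact sets.
- In suitable flat trivializations over the universal cover of each $X^i$, the monodromy representations of $\iota_j^*H_j$ converge to that of $H$, and the period maps converge smoothly on compact sets.

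This allows punctures to collide and the curves to break into components.

**Theorem 10.** *Suppose that $H_j$ converges to $H$ and $\deg H_j\to\deg H$. Suppose that no $H_j$ and no $H|_{X^i}$ is exceptional. Then*
$$\chi(X_j)\,\lambda_2(H_j)\longrightarrow\sum_i\chi(X^i)\,\lambda_2(H|_{X^i}).$$

*Proof.* Choose a harmonic family $\nu^j$ on $Z$ for each $H_j$, and pull it back to the universal covers of the $X^i$. For $\varphi\in C(Z)$, the functions $z\mapsto\int\varphi\,d\nu^j_z$ are uniformly bounded, and they are harmonic for a convergent sequence of complex structures. By interior estimates and a diagonal argument, every subsequence has a further subsequence along which they converge locally uniformly for all $\varphi$. The limit is a harmonic family $\nu$ for $H$. It is equivariant because the monodromies converge.

Let $K\subset X$ be compact. The forms $\iota_j^*a^j_\Pi$ converge to $a_\Pi$, locally uniformly in $z$ and uniformly in $\Pi$. Hence
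$$\int_{\iota_jK}\int_Za^j_\Pi\,d\nu^j\longrightarrow\int_K\int_Za_\Pi\,d\nu .$$
By (3), the contribution of $X_j\setminus\iota_jK$ is at most
$$C_n\Big(4\pi\deg H_j-\int_{\iota_jK}\Theta_j\Big)\longrightarrow C_n\int_{X\setminus K}\Theta ,$$
which is arbitrarily small for large $K$. So the double integrals in (5) converge along the subsequence.

By Theorem 9 for each $H|_{X^i}$, the limit does not depend on $\nu$ and has the asserted value. Hence the whole sequence converges. ∎

## 6. Analytic dependence on the base

**Theorem 11.** *Let $X_p$ be a holomorphic family of curves of fixed finite type. Let $H_p$ be large variations over $X_p$ whose monodromy is locally independent of $p$. Then $\lambda_2(H_p)$ is real-analytic in $p$.*

The proof adapts Le Page's contraction argument [LP]; compare Peres [Pe] for products of random matrices. We handle cusps with a weight, in the manner of Hairer and Mattingly [HM].

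*Proof.* Fix one member $(X,H)$, and let $E$ be $V_0$ or $\Lambda^2V_0$. By Proposition 7, $E$ is irreducible and $\mu_1>\mu_2$. Its top exponent is $\lambda_1$ or $\lambda_1+\lambda_2$ respectively. So it suffices to show that $\mu_1$ is analytic.

Choose smooth compactly supported Beltrami differentials $\beta_1,\dots,\beta_N$ dual to a basis of the integrable holomorphic quadratic differentials on $X$. The complex structures $J_t$ defined by $\sum t_i\beta_i$, for small $t\in\mathbb C^N$, give a holomorphic chart of Teichmüller space.

Since $J_t=J_0$ near the cusps, the hyperbolic metric of $J_t$ is bi-Lipschitz to that of $J_0$. So we may compute the top exponent $\mu_1(t)$ for $J_t$ using the fixed Hodge norm of $H$. Define $L_t$ by $dd^c_{J_t}u=(L_tu)\,dA$. Then $L_0=\Delta$, and $L_t=\Delta$ outside a fixed compact set. The coefficients of $L_t$ are real-analytic in $t$ in every $C^k$ norm.

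**Step 1: contraction.** Choose a smooth function $W\ge1$ on $X$ that equals $y^{1/2}$ high in each cusp, where $y$ is the standard height. Then $W$ is integrable, $\log W$ is Lipschitz, and $\Delta W\le C-W/4$. So the heat semigroup $P_s=e^{s\Delta}$ satisfies
$$P_sW\le e^{-s/4}W+C_2\tag{6}$$
for some $C_2>0$.

Let $\delta_z(\xi,\eta)=\|\xi\wedge\eta\|_z/(\|\xi\|_z\|\eta\|_z)$ be the projective distance. For distinct lines $\xi,\eta$, put
$$R=\delta_{z'}(\xi,\eta)/\delta_z(\xi,\eta).$$
Let $\mathbb E_s$ denote integration in $z'$ against the heat kernel of $\mathbb H$ at time $s$, centred at $z$. This kernel is radial, $\operatorname{dist}(z,z')$ has all exponential moments, and $\operatorname{dist}(z,z')/s\to1$ in $L^1$.

Since $|\log R|\le C\operatorname{dist}(z,z')$, we have $\mathbb E_s\log R\le C_1s$ for $s\ge1$. The average of $\log R$ over the circle of radius $r$ is
$$r\big(G_r(z,\xi\wedge\eta)-G_r(z,\xi)-G_r(z,\eta)\big).$$
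Bound the first term using the operator norm on $\Lambda^2E$, which grows at rate $\mu_1+\mu_2$, and apply Lemma 6 to the other two. With $c_0=(\mu_1-\mu_2)/2$, this shows that for every compact $K\subset X$ and all large $s$,
$$\mathbb E_s\log R\le-c_0s\qquad\text{for all $z$ over $K$ and all }\xi\ne\eta .$$

Take $\kappa=c_0/C_2$ and $K=\{\kappa W\le4(C_1+c_0)\}$, and fix such a time $s_0\ge4$. By (6), $P_{s_0}W-W\le C_2-W/2$. Treating $K$ and its complement separately, we get everywhere
$$\mathbb E_{s_0}\log R+\kappa s_0(P_{s_0}W-W)\le-\kappa s_0W/4 .$$
Put $W_\alpha=1+\alpha\kappa s_0W$. Taylor expansion in $\alpha$ gives, uniformly in $z,\xi,\eta$,
$$\mathbb E_{s_0}\big[R^\alpha W_\alpha(z')\big]\le W_\alpha(z)-\tfrac14\alpha\kappa s_0W(z)+O(\alpha^2W(z)).$$
Fix $\alpha\in(0,1)$ so small that the right side is at most $\theta W_\alpha(z)$ for some $\theta<1$. The ratio $R$ is multiplicative along paths, so iteration gives $\varepsilon>0$ with
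$$\mathbb E_s\big[R^\alpha W(z')\big]\le Ce^{-\varepsilon s}W(z)\qquad(s\ge0).\tag{7}$$

**Step 2: the Poisson equation.** For $k=0,2$, let $|\cdot|_{k,z}$ be the $C^{k,1/2}$ norm on $B(z,1)$. Let $\mathcal B_k$ be the Banach space of invariant functions $\varphi$ on $\mathbb H\times\mathbb P(E)$ satisfying
$$|\varphi(\cdot,\xi)|_{k,z}\le CW(z),\qquad|\varphi(\cdot,\xi)-\varphi(\cdot,\eta)|_{k,z}\le CW(z)\,\delta_z(\xi,\eta)^\alpha,$$
normed by the best constant $C$.

Let $\varphi\in\mathcal B_0$ have norm $1$, and let $P_s$ act in the variable $z$. By (6) and (7), $|P_s\varphi|\le CW$ and
$$|P_s\varphi(z,\xi)-P_s\varphi(z,\eta)|\le Ce^{-\varepsilon s}W(z)\,\delta_z(\xi,\eta)^\alpha.\tag{8}$$
Let $\psi_s(z)$ be the average of $P_s\varphi(z,\cdot)$ over the unit sphere of $\|\cdot\|_z$. This is a function on $X$, and it lies within $Ce^{-\varepsilon s}W$ of $P_s\varphi$.

By (6) and the positivity of the heat kernel, Harris's theorem [HM] applies on $X$. It gives $|P_r\psi_s-c_s|\le Ce^{-\varepsilon'r}W$, where $c_s$ is the mean of $\psi_s$ and $\varepsilon'>0$. Therefore
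$$|P_{r+s}\varphi-c_s|\le C(e^{-\varepsilon s}+e^{-\varepsilon'r})W .$$
So there is a constant $c(\varphi)$ such that $\sup|P_s\varphi-c(\varphi)|/W$ decays exponentially, uniformly in $\varphi$. Define
$$S\varphi=-\int_0^\infty\big(P_s\varphi-c(\varphi)\big)\,ds .$$
Then $\Delta S\varphi+c(\varphi)=\varphi$ in the sense of distributions, for each $\xi$.

The decay just proved and (8) give the two pointwise bounds on $S\varphi$ required in $\mathcal B_2$. Interior Schauder estimates, applied to $S\varphi(\cdot,\xi)$ and to $S\varphi(\cdot,\xi)-S\varphi(\cdot,\eta)$, give the bounds on derivatives. Thus $S:\mathcal B_0\to\mathcal B_2$ and $c:\mathcal B_0\to\mathbb R$ are bounded linear maps.

**Step 3: perturbation.** The operator $T_t\varphi=L_tS\varphi+c(\varphi)$ on $\mathcal B_0$ is analytic in $t$, and $T_0$ is the identity. By (B), $L_t\log\|\xi\|$ belongs to $\mathcal B_0$ and is analytic in $t$. For small $t$, put $\varphi_t=T_t^{-1}(L_t\log\|\xi\|)$. Then
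$$dd^c_{J_t}\big(\log\|\xi\|-S\varphi_t\big)=c(\varphi_t)\,dA .$$
Integrate this over $X$ against a $J_t$-harmonic family on $\mathbb P(E)$. Since $W$ is integrable, Lemma 5(a) removes the term $S\varphi_t$. By Lemmas 5(b) and 6, the left side becomes $2\pi\chi\,\mu_1(t)$. The right side becomes $2\pi\chi\,c(\varphi_t)$. Hence $\mu_1(t)=c(\varphi_t)$ is analytic. ∎

## 7. Families of quartics

### The degree

For a smooth quartic $q$, put $N(q)=\int_{q=0}|\operatorname{Res}(\Omega/q)|^2$, where $\Omega$ is the standard form on $\mathbb P^3$. Call a family $F$ over $B$ *mild* if:

- no $F_b$ is zero, and the general fibre is smooth;
- near each singular fibre $b_0$ we have $\log N(F_b)=o(\log|b-b_0|)$, in a local frame of $A$.

Mildness is preserved by finite base change.

*A mild family has $\deg H_F=\deg A$.* Indeed, the residue identifies $A$ with $H^{2,0}$ over the smooth locus, and $\Theta=-dd^c\log N(F_b)$. By the growth condition, the subharmonic function $-\log N(F_b)$ extends across $b_0$ with no mass at $b_0$. So $\Theta/4\pi$ represents $c_1(A)$.

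The growth condition holds at fibres with only rational double points. After a local base change such a family has a simultaneous crepant resolution, by Brieskorn's theorem. So $N(F_b)$ has a finite positive limit. In particular, Lefschetz families are mild, since their singular fibres are nodal.

### A mild non-exceptional pencil with $\lambda_2=0$

Take the Dwork pencil
$$F_b=x_0x_1x_2x_3+b\,(x_0^4+x_1^4+x_2^4+x_3^4).$$
We use its classical properties [Ha].

Its singular fibres are nodal, except at $b=0$. At $b=0$ the periods of $\operatorname{Res}(\Omega/F_b)$ satisfy a hypergeometric equation of order three with exponents $0,0,0$. Hence $N(F_b)=O(|\log|b||^4)$. Also $N(F_b)$ is bounded below, as one sees by integrating near a smooth point of the central fibre. So the pencil is mild.

The line $H^{2,0}$ lies in a real local subsystem of rank three, namely the invariants of the group $\{\operatorname{diag}(\zeta_0,\dots,\zeta_3):\zeta_i^4=1,\ \prod\zeta_i=1\}$. So $\dim V_0=3$ and $\lambda_2=0$.

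### A mild non-exceptional pencil with $\lambda_2=\lambda_1$

Let $\sigma$ multiply $x_3$ by $\zeta=e^{2\pi i/3}$. The $\sigma$-invariant quartics form an $18$-dimensional space $\mathcal L$. They are
$$q=x_3^3\,\ell(x_0,x_1,x_2)+Q(x_0,x_1,x_2),$$
with $\ell$ linear and $Q$ quartic.

Take a general pencil in $\mathcal L$. Along it $\ell$ is never zero. The plane curve $Q=0$ is smooth or has one node, so it is irreducible. The line $\ell=0$ avoids the node. The point $(0:0:0:1)$ is smooth on every member, and the singular points are of two kinds.

- If $x_3=0$, the point is the node of $Q$, and the singularity has type $A_2$.
- If $x_3\neq0$, the line $\ell=0$ is tangent to $Q=0$. In affine coordinates $(u,v)$ with $\ell=u$, write $q=u\,(x_3^3+Q_1(u,v))+Q(0,v)$. The bracket can serve as a third local coordinate, and $Q(0,v)\not\equiv0$. So the singularity has type $A_r$.

The general member is smooth, so the pencil is mild.

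The automorphism $\sigma$ acts on $H^{2,0}$ by $\zeta$. It therefore acts on $V_0$ as a flat isometry of the Hodge norms satisfying $\sigma^2+\sigma+1=0$. All exponents on $V_0$ then have even multiplicity, so $\lambda_2=\lambda_1$.

It remains to show that $\dim V_0\ne4$. By Zariski's theorem, a general pencil has the same monodromy group as the whole smooth locus of $\mathbb P(\mathcal L)$. Since $V_0=\mathfrak hV$, the spaces $V_0$ of all general pencils are restrictions of a single local subsystem on that locus. Its complexification contains $H^{2,0}$ on a dense set, hence everywhere. So the period map of $\mathcal L$ has rank at most $\dim V_0-2$.

By Griffiths' residue calculus, the kernel of the differential of the period map at $q$ is spanned by the quartics $x_i\,\partial q/\partial x_j$. Its $\sigma$-invariant part is spanned by the ten of them with $i,j\le2$ or $i=j=3$. So the rank on $\mathcal L$ is at least $8$, and $\dim V_0\ge10$.

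### Proof of Theorem 2

Two sections of $A$ without common zeros define a map $\phi:B\to\mathbb P^1$ with $\phi^*\mathcal O(1)=A$. The pullback of a general pencil lies in $\mathcal P$. So $\mathcal P$ is a nonempty Zariski open subset of a vector space, hence dense and connected.

The monodromy of a general pencil is Zariski dense in $O(2,19)$ [Be], and that of its pullback has finite index in it. The monodromy is locally constant over $\mathcal P$. So every $H_F$ with $F\in\mathcal P$ is large, with $V_0=V$.

Since $\deg H_F=k$, formula (1) gives $\lambda_1$. By Theorem 11, $\lambda_2$ is real-analytic on $\mathcal P$. By Proposition 7, its image is an interval contained in $(0,\lambda_1)$.

Let $F^0$ be the pullback by $\phi$ of one of the two special pencils. It is mild, so $\deg H_{F^0}=k$. The algebra $\mathfrak g$ is unchanged by the pullback. So $H_{F^0}$ is of type (i) or (ii) in Proposition 7, and $\lambda_2/\lambda_1$ is $0$ or $1$ respectively.

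Choose $F^j\in\mathcal P$ with $F^j\to F^0$. We check that $H_{F^j}$ converges to $H_{F^0}$. There are radii $r_j\to0$ such that all singular fibres of the families $(1-u)F^0+uF^j$, for $0\le u\le1$, lie within $r_j$ of the punctures of $X_{F^0}$. Let $\iota_j$ be the identity outside the discs of radius $3r_j$ about these punctures. Inside them, let it push each punctured disc onto the annulus with radii $2r_j$ and $3r_j$. Parallel transport in $u$ identifies the local systems, and the period maps converge smoothly on compact sets.

All the degrees equal $k$, so Theorem 10 applies. It shows that
$$\frac{\lambda_2(F^j)}{\lambda_1}=\frac{\chi(X_{F^j})\,\lambda_2(F^j)}{k}$$
tends to $0$ for the first special pencil and to $1$ for the second. So the image of $\lambda_2$ is all of $(0,\lambda_1)$. ∎

### Proof of Corollary 3

(1) A nonconstant real-analytic function on a connected manifold has closed level sets of measure zero, and there are only countably many algebraic numbers. The Kuga–Satake exponents are computed in [Fi].

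(2) Two embeddings of $\mathbb Q(e^{\pi i/4})$ that are not complex conjugate map it densely into $\mathbb C\times\mathbb C$. So the pairs of conjugate pencils meet the nonempty open set $\lambda_2^{-1}(I)\times\lambda_2^{-1}(I')$.

(3) Take a Lefschetz pencil with $\lambda_2/\lambda_1=r$. The primitive lattice in degree $2d$ is $\Lambda_{2d}=\langle-2d\rangle\oplus U^2\oplus E_8(-1)^2$. Over $\mathbb Q$, the forms $U$ and $E_8$ are isometric to all their positive rational multiples. For $E_8$, which is rationally a sum of eight squares, this follows from the four-square theorem. Hence $\Lambda_4(d/2)\otimes\mathbb Q\cong\Lambda_{2d}\otimes\mathbb Q$.

After a finite unramified cover of the base, the monodromy therefore lies in a principal congruence subgroup $\Gamma'\subset O(\Lambda_{2d})$ of any chosen level. For sufficiently divisible level, there is a universal polarized K3 surface over $\Gamma'\backslash D$ outside the divisor formed by the hyperplanes orthogonal to $(-2)$-vectors [Hu, Ch. 6].

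The period map is algebraic by Borel's theorem. Its image is not contained in that divisor, because $V_0=V$. Remove the finitely many points mapping to the divisor, and pull back the universal family. Neither the cover nor the removal of points changes $\lambda_2/\lambda_1$: pull back a harmonic family and use (1) and (5). ∎

## 8. Proof of Theorem 1

The conditions are necessary by Lemma 4 and (1). To realize the spectra it suffices to treat $n=3$.

Consider a polarized real variation of weight one and rank four, with nonnegative exponents $\mu_1\ge\mu_2$. Its primitive second exterior power is of K3 type, with $n=3$ and
$$(\lambda_1,\lambda_2)=(\mu_1+\mu_2,\ \mu_1-\mu_2).$$

**Building blocks.** Let $0<c\le\chi$, with $c$ an integer if $X$ is compact. By [He], $X$ carries a conformal hyperbolic metric of area $2\pi c$ with the following singularities.

- If $X$ is compact, there is one cone point, of angle $2\pi(1+\chi-c)$.
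- Otherwise, one puncture has cone angle $2\pi(\chi-c)$, where angle zero means a cusp, and the other punctures are cusps.

The developing map $\tau:\mathbb H\to\mathbb H$ is holomorphic, and it is equivariant for a homomorphism $\Gamma\to PSL_2(\mathbb R)$. For $c=0$ we take a constant map and the trivial homomorphism.

The symmetric square is of K3 type with $\Theta=2\tau^*dA$, so its top exponent is $c/\chi$. The homomorphism lifts to $SL_2(\mathbb R)$ if $X$ is noncompact or if the Euler number $c$ is even. It then gives a rank two variation $E_c$ of weight one, with exponent $c/2\chi$.

If $X$ is noncompact, the sums $E_c\oplus E_{c'}$ realize all of $\mathcal T$.

**The endpoints in the compact case.** Let $X$ be compact, and fix an integer $d$ with $0\le d\le\chi$. We must realize
$$\lambda_1=d/\chi,\qquad 0\le\lambda_2\le\min(d,\chi-d)/\chi .$$
The upper endpoint is given by $E_c\oplus E_{2d-c}$ with $c=\min(2d,\chi)$. This settles $d=0$ and $d=\chi$, so assume $0<d<\chi$.

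If $d$ is even, the lower endpoint is given by $E_d\oplus E_d$. If $d$ is odd, take $c=d$ and lift the images of the standard generators of $\Gamma$ to $SL_2(\mathbb R)$. The product of their commutators is $-1$. Tensor the first pair with two anticommuting reflections in $O(2)$, and the others with the identity. This defines a representation in $Sp_4(\mathbb R)$. Together with $\tau$ it gives a variation with $\mu_1=\mu_2=d/2\chi$, so $\lambda_2=0$.

**Joining the endpoints.** Put $G=Sp_4(\mathbb R)$. Let $\mathcal V$ be the space of pairs $(\rho,f)$, where $\rho\in\operatorname{Hom}(\Gamma,G)$ and $f$ is an equivariant holomorphic map to Siegel space whose Hodge bundle has degree $d$.

This is a real-analytic space. Indeed, pairs consisting of a representation in $Sp_4(\mathbb C)$ and a holomorphic section of the associated Lagrangian Grassmannian bundle form a complex space, open in a relative Douady space [Po]. The space $\mathcal V$ is open in the locus where the representation is real.

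We claim that $\mathcal V$ is connected. García-Prada and Mundet i Riera [GM] proved that, for $0<d<\chi$, the minima of the Hitchin function form a connected subset $\mathcal N(d)$ of the moduli space of $G$-Higgs bundles of degree $d$. These minima are the polystable Higgs bundles for which one of the two components of the Higgs field vanishes. Under the nonabelian Hodge correspondence, they are the classes of representations admitting an equivariant holomorphic map.

So there is a continuous surjection $\mathcal V/G\to\mathcal N(d)$. It is injective, because an equivariant harmonic map is unique up to the centralizer of $\rho$ [Cor]. Its source is compact: normalize $f$ at one point, then use the Schwarz lemma and Montel's theorem. So it is a homeomorphism. Since $G$ is connected, $\mathcal V$ is connected.

It follows that the two endpoint variations are joined in $\mathcal V$ by a finite chain of real-analytic arcs, each parametrized by $[0,1]$. This is a consequence of the uniformization theorem for real-analytic sets [BM].

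**Intermediate values.** On $\mathcal V$ we have $\lambda_2=2\mu_1-d/\chi$. It remains to show that $\mu_1$ has the intermediate value property along each arc.

The representations $\rho_t$ along an arc extend holomorphically to a complex neighbourhood of $[0,1]$. There $\mu_1(t)$ is subharmonic, by the standard argument [CS]. Namely, let $\gamma(v,R)\in\Gamma$ be the cocycle of the geodesic flow defined by a relatively compact fundamental domain. Then $\mu_1(t)$ is the decreasing limit, along $R=2^j$, of the nonnegative subharmonic functions
$$\frac1R\int_{T^1X}\log\|\rho_t(\gamma(v,R))\|\,dv,$$
where $dv$ is the Liouville probability measure.

Suppose $\mu_1$ takes values both below and above $y$ on $[0,1]$. By upper semicontinuity, $\{t\in[0,1]:\mu_1(t)<y\}$ is a nonempty, proper, relatively open subset. So one of its components is an interval with an endpoint $t_0$ at which $\mu_1(t_0)\ge y$.

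An interval is not thin at its endpoints [Ra, Theorem 3.8.3]. Hence $\mu_1(t_0)$ equals the upper limit of $\mu_1$ along that interval, which is at most $y$. So $\mu_1(t_0)=y$. ∎
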